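\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gh}{\widehat{\mathfrak{g}}}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\Lf}{\mathfrak{L}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Eb}{\boldsymbol{E}}
\newcommand{\cox}{\mathsf{h}}
\newcommand{\Ys}{\mathsf{Y}}
\newcommand{\Ns}{\mathsf{N}}
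\newcommand{\Ws}{\mathsf{W}}
\newcommand{\Vs}{\mathsf{V}}
\newcommand{\qs}{\mathsf{q}}
\newcommand{\vac}{|0\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title[AGT on ALE spaces of types D and E]{AGT relations for $U(r)$ quiver gauge theories\\ on ALE spaces of types D and E}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma\subset SL(2,\C)$ be a finite subgroup of type $D_n$ or $E_n$. For every $r\geq1$ we construct from free fields a vertex algebra $\Wc_r(\Gamma)$ of central charge $r(n+1)+4(r^3-r)/|\Gamma|$. We show that it acts irreducibly on the equivariant cohomology of the moduli spaces of rank $r$ framed sheaves on $\C^2/\Gamma$, for every holonomy at infinity, abelian or not. The fundamental classes give a Whittaker vector. The part of the Carlsson--Okounkov operator which preserves the first Chern class is the product of a bosonic exponential and a primary field with a null vector at level two, and such a field is unique up to a scalar. This proves the AGT correspondence for pure, linear and cyclic $U(r)$ gauge theories on the orbifold $\C^2/\Gamma$ and on its minimal resolution.
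\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and summary}

\subsection{AGT relations and non-toric ALE spaces}

The AGT correspondence \cite{AGT,Wy} identifies instanton partition functions of $\mathcal N=2$ gauge theories with conformal blocks. Geometrically it consists of three assertions about moduli spaces of framed sheaves:
\begin{enumerate}
\item a vertex algebra acts irreducibly on their localized equivariant cohomology;
\item their fundamental classes form a Whittaker vector;
\item the Ext operator is, up to a free boson factor, a primary field.
\end{enumerate}
On $\C^2$ the algebra is $\Wc(\mathfrak{gl}_r)$. There (1) and (2) are theorems of Schiffmann--Vasserot \cite{SV1} and Maulik--Okounkov \cite{MO}. Assertion (3) is due to Carlsson--Okounkov in rank one \cite{CO}, and to Negu\c{t} in rank two and, in K-theory, in any rank \cite{Ne1,Ne2}.

For the ALE space attached to a cyclic group $\Gamma$, Belavin--Feigin \cite{BF} and Nishioka--Tachikawa \cite{NT} proposed a coset algebra. The case $r=|\Gamma|=2$ is studied in \cite{BBFLT}, and Pedrini, Sala and Szabo \cite{PSS} proved (1)--(3) in rank one. Maps from affine Yangians of type A to cosets are constructed in \cite{Ue}.

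This paper treats all the other ALE spaces, in all ranks. For them Nakajima's affine Lie algebra action \cite{N94,N98} is still available, but three features of the cyclic case are lost. The surface is not toric, so the fixed points on the moduli spaces are not isolated and the usual sums over Young diagrams are unavailable. The coset comes from level--rank duality in type A and has no evident analogue. Finally, the flat connection at infinity can be irreducible of dimension greater than one, so localization does not reduce the problem to rank one. A vertex algebra is expected on general physical grounds \cite{FG}. However, beyond the Hilbert schemes covered by \cite{CO}, we know of no earlier formulation of (1)--(3) for these spaces.

\subsection{Summary of results}

Let $\Gamma\subset SL(2,\C)$ be finite and non-abelian, and let $\g$ be the corresponding simple Lie algebra, of type $D_n$ or $E_n$. Only scalar matrices commute with $\Gamma$, so $\varepsilon_1=\varepsilon_2=\varepsilon$. Put
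\[
\hbar=2\varepsilon\ ,\qquad \kappa=-|\Gamma|\,\varepsilon^2\ .
\]
Take $r$ commuting copies $y^p(z)$, $y\in\g$, of the level one currents of $\gh$, and $r$ free bosons with $b^p(z)\,b^q(z')\sim\kappa\,\delta_{pq}(z-z')^{-2}$. Let $\{x_A\}$ be an orthonormal basis of $\g$ and $\rho_p=\frac{r+1}{2}-p$. We define $\Wc_r=\Wc_r(\Gamma)$ to be the vertex algebra generated by
\begin{equation}\label{eq:miura}
y=\sum_p y^p\ ,\qquad
S(y)=\sum_p\big(b^p+\hbar\rho_p\,\partial\big)y^p+\frac{\hbar}{2}\sum_{p<q}\sum_A\,[y,x_A]^p\,x_A^q\qquad(y\in\g)\ .
\end{equation}
It has a conformal vector of central charge
\[
c=r\,(n+1)+\frac{4\,(r^3-r)}{|\Gamma|}\ .
\]
This has the same form as the prediction of \cite{NT} for cyclic groups, with the Euler number $n+1$ of the resolution in the first term and $|\Gamma|$ in the second. The algebra splits as the Heisenberg algebra of $b=\sum_pb^p$ times the algebra $\Wc_r^\circ$ generated by $y$ and $T(y)=S(y)-\frac1r\,b\,y$.

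Let $\HH_w$ be the total localized equivariant cohomology of the moduli spaces of $\Gamma$-equivariant framed sheaves on $\PP^2$ whose framing is a representation $w$ of $\Gamma$ of dimension $r$.

\begin{theorem*}[Theorem \ref{thm:action}]
For every $w$, the space $\HH_w$ is an irreducible $\Wc_r$-module. The currents act by Nakajima's operators, and the fields $S(y)$ are determined by the first Chern classes of the tautological bundles. If $w$ is a sum of characters, then $\HH_w$ is a Fock module of the free fields in \eqref{eq:miura}.
\end{theorem*}

Write $\HH_w$ as the tensor product of a Fock space for $b$ and a $\Wc_r^\circ$-module $\HH_w^\circ$. Let $\Vs(z)$ be the part of the Ext operator from $\HH_w$ to $\HH_{w'}$ which preserves the first Chern class, and let $\nu$ be its mass parameter. Our main result is the following.

\begin{theorem*}[Theorem \ref{thm:main}]
One has
\[
\Vs(z)=\exp\Big(\frac{\nu}{\kappa}\sum_{m>0}\frac{z^m}{m}\,b_{-m}\Big)\exp\Big(\frac{\hbar-\nu}{\kappa}\sum_{m>0}\frac{z^{-m}}{m}\,b_{m}\Big)\otimes\Phi(z)\ ,
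\]
where $\Phi$ is a $\gh$-invariant primary field of $\Wc_r^\circ$ which satisfies
\[
\big(T(f)_{-1}+\nu f_{-1}\big)\big(T(f)_{-1}+(\nu-\hbar)f_{-1}\big)\,\Phi=0
\]
for every root vector $f\in\g$. These properties determine $\Phi$ up to a scalar. Its conformal dimension is $r(r-1)\,\nu(\nu-\hbar)/2\kappa$.
\end{theorem*}

By the uniqueness statement, the matrix elements of $\Phi$ are defined by the vertex algebra alone. We deduce the AGT relations.

\begin{theorem*}[Theorems \ref{thm:pure}, \ref{thm:quiver} and \ref{thm:chamber}]
The sum of the fundamental classes with vanishing first Chern class is a Whittaker vector for $\Wc_r$, and its norm is the partition function of the pure $U(r)$ theory. The partition functions of the linear and cyclic $U(r)$ quiver theories are products of a free boson factor and a conformal block of $\Wc_r^\circ$, on the sphere and on the torus respectively. All of them are the same for the orbifold and for its minimal resolution.
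\end{theorem*}

For $r=2$ the commutant of $\gh$ in $\Wc_2^\circ$ has central charge $2+\frac{6}{n-2}$, $\frac{20}{7}$, $\frac{11}{5}$, $\frac{17}{10}$ in types $D_n$, $E_6$, $E_7$, $E_8$. For instance, $SU(2)$ gauge theory on the $E_8$ space is described by the $E_8$ currents at level two together with a boson with background charge coupled to the Ising model.

The partition functions are treated as formal power series. We do not give a presentation of $\Wc_r$ by closed operator products, and none is needed.

\subsection{Outline}

Section \ref{sec:algebras} introduces the algebras and Section \ref{sec:moduli} the moduli spaces. Section \ref{sec:reps} constructs the action. As in \cite{MO,SV1}, we pass from rank one to rank $r$ by a coproduct, here the one of \cite{GNW}. Non-abelian holonomies are reached through scale-invariant instantons. Section \ref{sec:vertex} treats the Ext operator. Its residue identities follow a method used on $\C^2$ in \cite{KMZ,Ne1}. Uniqueness is reduced to a statement on level one Weyl modules of toroidal Lie algebras, a variant of results in \cite{CL,Ko}. Section \ref{sec:gauge} contains the AGT relations. Two vertex algebra computations are placed in the appendices.

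\section{Infinite-dimensional Lie algebras and vertex algebras}\label{sec:algebras}

Throughout, the ground field contains $\C(\varepsilon)$.

\subsection{Affine algebras}

Let $\tf\subset\g$ be a Cartan subalgebra and $\cox$ the Coxeter number. We normalize the invariant form so that roots have square length $2$. In types $D_n,E_6,E_7,E_8$ the pair $(\cox,|\Gamma|)$ equals $(2n-2,4n-8)$, $(12,24)$, $(18,48)$, $(30,120)$. Thus
\begin{equation}\label{eq:numerology}
\dim\g=n(\cox+1)\ ,\qquad (n-1)\,\kappa=-\tfrac14\,\hbar^2\,\cox(\cox-2)\ .
\end{equation}
The affine algebra $\gh$ is spanned by $x_m=xt^m$ and a central element $\mathfrak c$. Let $I=\{0,\dots,n\}$, let $C$ be the affine Cartan matrix, and let $\delta=\sum\delta_i\alpha_i$ be the imaginary root. The Chevalley generators are $x_i^\pm,\xi_i$, with $x_0^+=f_\theta\, t$ for the highest root $\theta$. For each positive real root $\alpha$ fix root vectors with $(x^+_\alpha,x^-_\alpha)=1$. The letters $e,f$ denote opposite root vectors of $\g$ with $(e,f)=1$, and in that context $h=[e,f]$.

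The irreducible integrable modules $\Vc_j$ of level one are indexed by the nodes with $\delta_j=1$. We use the following standard facts \cite{FK,Kac}.
\begin{itemize}
\item[(L1)] Each $\tf$-weight space of $\Vc_j$ is a Fock space for the modes of $\tf$. The $\tf$-weights of $\Vc_0$ form the root lattice.
\item[(L2)] On $\Vc_j$ one has $f(z)^2=0$ and ${:}e(z)f(z){:}+{:}f(z)e(z){:}={:}h(z)^2{:}$.
\item[(L3)] With $u=t^{-1}$, the module $\Vc_0$ is the quotient of $U(\g[u])$ by the left ideal generated by $\g$ and $(fu)^2$.
\end{itemize}

\subsection{Toroidal algebras and affine Yangians}

Let $\Lf=\bigoplus_{k\ge0}\Lf_k$ be the universal central extension of $\g[t^{\pm1},u]$, graded by the degree in $u$. Then $\Lf_0=\gh$. For $k\geq1$ the space $\Lf_k$ is spanned by the $yt^mu^k$ and by central elements $c_{k,m}$, $m\in\Z$, with
\begin{equation}\label{eq:toroidal}
[x_l\,,\,yt^mu^k]=[x,y]\,t^{l+m}u^k+l\,(x,y)\,c_{k,l+m}\ .
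\end{equation}
As a $\gh$-module, $\Lf_k$ is generated by any one vector $ft^mu^k$. The shift $m\mapsto m+1$ is an automorphism of this module, which we denote by $t$. There is also a map of $\gh$-modules
\[
\ev\colon\Lf_1\to\gh\ ,\qquad yt^mu\mapsto y_m\ ,\qquad c_{1,m}\mapsto\delta_{m,0}\,\mathfrak c\ .
\]

The affine Yangian $Y$ has generators $x^\pm_{i,k},\xi_{i,k}$ with $i\in I$, $k\geq0$. The relations are the Serre relations together with
\begin{gather*}
[\xi_{i,k},\xi_{j,l}]=0\ ,\qquad[\xi_{i,0},x^\pm_{j,l}]=\pm C_{ij}\,x^\pm_{j,l}\ ,\qquad[x^+_{i,k},x^-_{j,l}]=\delta_{ij}\,\xi_{i,k+l}\ ,\\
[\phi_{i,k+1},x^\pm_{j,l}]-[\phi_{i,k},x^\pm_{j,l+1}]=\pm\tfrac{\hbar}{2}\,C_{ij}\,\big(\phi_{i,k}x^\pm_{j,l}+x^\pm_{j,l}\phi_{i,k}\big)\qquad(\phi=\xi,x^\pm)\ .
\end{gather*}
For $\hbar=0$ they give a presentation of $\Lf$, in which $\sum_i\delta_i\xi_{i,k}=c_{k,0}$ \cite{MRY}, \cite[Section 4]{GRW}. Hence, if $Y$ is filtered by the second index of the generators, then $\operatorname{gr}Y$ is a quotient of $U(\Lf)$. The elements $\tilde\xi_i=\xi_{i,1}-\frac\hbar2\xi_{i,0}^2$ satisfy $[\tilde\xi_i,x^\pm_{j,k}]=\pm C_{ij}x^\pm_{j,k+1}$, so they generate $Y$ together with $\gh$.

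All our $Y$-modules will be graded, integrable and in category $\mathcal O$. On them the sum
\[
Q(h)=\frac12\sum_{\alpha>0\ \mathrm{real}}\alpha(h)\,x^-_\alpha x^+_\alpha
\]
is locally finite, for any $h$ in the span of the $\xi_i$. By \cite[Theorem 4.9]{GNW}, the tensor product of two such modules is a $Y$-module in which $\gh$ acts diagonally and $\tilde\xi_i$ acts by
\begin{equation}\label{eq:coproduct}
\tilde\xi_i\otimes1+1\otimes\tilde\xi_i-\hbar\sum_{\alpha>0\ \mathrm{real}}(\alpha,\alpha_i)\,x^-_\alpha\otimes x^+_\alpha\ .
\end{equation}

\begin{lemma}\label{lem:J}
For every such module $M$ there is a unique $\gh$-equivariant map $J\colon\Lf_1\to\End M$ with $J(\xi_{i,1})=\tilde\xi_i+\hbar\,Q(\xi_i)$. For $\ell\in\Lf_1$ one has $J(\ell)=\tilde\ell+\hbar\,q_\ell$, where $\tilde\ell\in Y$ has symbol $\ell$ and $q_\ell$ is a locally finite quadratic expression in $\gh$. Both are independent of $M$.
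\end{lemma}

\begin{proof}
Put $J_i=\tilde\xi_i+\hbar Q(\xi_i)$. By \cite[Section 3]{GNW} there are operators $J_i^\pm$ with
\[
[J_i,x_j^\pm]=\pm C_{ij}J_j^\pm\ ,\quad [J_i^+,x_j^-]=[x_i^+,J_j^-]=\delta_{ij}J_i\ ,\quad[J_i^\pm,x_j^\pm]=[x_i^\pm,J_j^\pm]\ .
\]
These are the relations of $\Lf$ in degree one, apart from the Serre relations. The latter follow by commuting the Serre relations of $\gh$ with linear combinations of the $J_i$. So $J$ exists. The other claims hold because the $\xi_{i,1}$ generate $\Lf_1$.
\end{proof}

We put $S(y)_m=J(yt^mu)$ and $b_m=J(c_{1,m})$. By \eqref{eq:toroidal},
\begin{equation}\label{eq:xS}
[x_l,S(y)_m]=S([x,y])_{l+m}+l\,(x,y)\,b_{l+m}\ ,\qquad[x_l,b_m]=0\ .
\end{equation}

\subsection{The vertex algebra $\Wc_r$}

Let $\Fc_a$ be the Fock module of $[b_l,b_m]=l\kappa\,\delta_{l+m,0}$ on which $b_0=a$. The algebra $\Wc_r$ is the subalgebra of $(\Fc_0\otimes\Vc_0)^{\otimes r}$ generated by \eqref{eq:miura}. A field $P$ of weight $d$ is expanded as $\sum P_mz^{-m-d}=\sum P_{(m)}z^{-m-1}$. One has
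\[
x_{(1)}\sum_A[y,x_A]^px_A^q=[x,y]^q-[x,y]^p=-x_{(1)}\big(\partial y^p-\partial y^q\big)\ .
\]
It follows that $x_{(1)}S(y)=(x,y)\,b$ and $x_{(2)}S(y)=0$. So $b\in\Wc_r$, and the modes of \eqref{eq:miura} satisfy \eqref{eq:xS}. The fields $T(y)=S(y)-\frac1r\,b\,y$ commute with $b$ and satisfy
\begin{equation}\label{eq:xT}
[x_l,T(y)_m]=T([x,y])_{l+m}\ .
\end{equation}

\begin{proposition}\label{prop:conformal}
Let $L^p$ be the Sugawara vector of the $p$-th copy of $\Vc_0$. The conformal vector
\[
L=\sum_p\Big(L^p+\frac{(b^p)^2}{2\kappa}+\frac{\hbar\rho_p}{\kappa}\,\partial b^p\Big)
\]
has central charge $r(n+1)+4(r^3-r)/|\Gamma|$ and belongs to $\Wc_r$. More precisely,
\begin{equation}\label{eq:SS}
\sum_AS(x_A)_{(1)}S(x_A)=2\kappa\,(\dim\g)\,L+\tfrac14\,\hbar^2\,\cox(\cox-2r)\sum_A{:}x_Ax_A{:}\ .
\end{equation}
\end{proposition}

The proof is in Appendix \ref{app:conformal}. It uses the precise value of $\kappa$. The conformal vector of $\Wc_r^\circ$ is $L^\circ=L-b^2/2r\kappa$.

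\subsection{Semi-degenerate fields}

A series $\Phi(z)=\sum_{m\in\Z}\Phi_mz^m$ of maps between graded modules is \emph{homogeneous} if $\Phi_m$ raises the degree by $m$.

\begin{definition}\label{def:primary}
A homogeneous series $\Phi(z)$ between two $\Z_{\ge0}$-graded $\Wc_r^\circ$-modules is a \emph{semi-degenerate field of momentum} $\nu$ if, for all $y\in\g$, $m\in\Z$ and all root vectors $f$,
\begin{itemize}
\item[(P1)] $[y_m,\Phi(z)]=0$,
\item[(P2)] $[T(y)_m,\Phi(z)]=z^{m+1}\,[T(y)_{-1},\Phi(z)]$,
\item[(P3)] $\big(\ad T(f)_{-1}+\nu f(z)\big)\big(\ad T(f)_{-1}+(\nu-\hbar)f(z)\big)\,\Phi(z)=0$.
\end{itemize}
\end{definition}

The products in (P3) are defined because $f(z)$ commutes with all the other factors. Conditions (P1) and (P2) say that $\Phi$ is primary, and (P3) is the null vector of the introduction. All roots are conjugate, so it suffices to impose (P3) for one $f$.

\begin{proposition}\label{prop:virasoro}
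After multiplication by a suitable power of $z$, a semi-degenerate field between irreducible modules satisfies
\[
[L^\circ_m,\Phi(z)]=z^m\big(z\partial_z+(m+1)\Delta_\nu\big)\Phi(z)\ ,\qquad\Delta_\nu=\frac{r(r-1)\,\nu(\nu-\hbar)}{2\kappa}\ .
\]
\end{proposition}

This is proved in Appendix \ref{app:virasoro}.

\section{Moduli spaces of framed sheaves}\label{sec:moduli}

\subsection{Quiver varieties}

The nodes $i\in I$ label the irreducible representations $R_i$ of $\Gamma$, with $\dim R_i=\delta_i$. For $w\in\Z_{\ge0}^I$ put $r=\sum\delta_iw_i$. For $v=\sum v_i\alpha_i$ let $\Mc(v,w)$ be the Nakajima quiver variety of representations generated by the framing \cite{N94,N98}. It parametrizes $\Gamma$-equivariant torsion free sheaves on $\PP^2$ whose restriction to the line at infinity $\ell_\infty$ is identified with $\Oc\otimes\bigoplus R_i^{\oplus w_i}$. We call $w$ the \emph{holonomy}, and say that it is \emph{abelian} if it is a sum of one-dimensional representations. The vector $\lambda=w-Cv$ records the rank and the first Chern class.

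Orient the Dynkin diagram and let $\langle v,v'\rangle=\sum_iv_iv_i'-\sum_{i\to j}v_iv_j'$. The variety $\Mc(v,w)$ is smooth of dimension $2D(v)$, where $D(v)=v\cdot w-\langle v,v\rangle$.

Let $\mathsf T$ be the product of the scaling torus $\C^*$ and a maximal torus of $\prod_iGL(w_i)$. Denote by $\tau$ the character of the linear functions on $\C^2$, with $c_1(\tau)=\varepsilon$, and by $a=(a_p)$ the weights of the framing spaces $W_i$. With the tautological bundles $V_i$ form the class
\[
U_i=\tau\Big(W_i+\sum_{j\sim i}V_j\Big)-(1+\tau^2)\,V_i
\]
of rank $\lambda_i$. It is the $R_i$-component of the derived fibre of the sheaf at the origin. Let $\chi$ run over the Chern roots of $U_i$, counted with signs, and put
\[
\Ys_i(u)=(-1)^{\langle\alpha_i,v\rangle}\prod_{\chi}(u-\chi)\ .
\]

By \cite{MN}, $H^*_{\mathsf T}(\Mc(v,w))$ is free over $\C[\varepsilon,a]$ and is generated by the Chern classes of the $V_i$. We set
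\[
\HH_w=\bigoplus_vH^*_{\mathsf T}\big(\Mc(v,w)\big)\otimes_{\C[\varepsilon,a]}\C(\varepsilon,a)\ ,\qquad
\langle g,g'\rangle=(-1)^{D(v)}\int_{\Mc(v,w)}g\,g'\ .
\]
The fixed loci are compact, so this form is defined by localization and is nondegenerate. We grade $\HH_w$ by $v_0$ and write $\vac$ for the class of the point $\Mc(0,w)$.

\subsection{Hecke operators}

Write a class as a polynomial $g(V)$ in the Chern classes. Let $g(V\pm u_i)$ be the result of adding to $V_i$, or subtracting from it, a line bundle with first Chern class $u$. Let $\oint$ extract the coefficient of $u^{-1}$ at $u=\infty$. Define
\begin{equation}\label{eq:hecke}
\begin{gathered}
x^+_{i,k}\,g=\oint u^k\,\frac{g(V+u_i)}{\Ys_i(u)}\ ,\qquad
x^-_{i,k}\,g=-\oint u^k\,\Ys_i(u+\hbar)\,g(V-u_i)\ ,\\
1+\hbar\sum_{k\ge0}\xi_{i,k}\,u^{-k-1}=\frac{\Ys_i(u+\hbar)}{\Ys_i(u)}\ ,
\end{gathered}
\end{equation}
where $V$ and $\Ys_i$ are taken on the target variety.

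These are the usual Hecke operators. Indeed, $U_i$ is represented by a map $\tau^2V_i\to N_i$ of vector bundles. The Hecke correspondence $\mathfrak P\subset\Mc(v,w)\times\Mc(v+\alpha_i,w)$ is smooth of half the dimension \cite{N98}. Over the first factor it is the locus of rank one quotients of $N_i$ which kill $V_i$. Over the second it is the locus of lines in $V_i$ which map to zero in $N_i$. Let $\mathcal L$ be its tautological line bundle. The projective bundle formula identifies $x^+_{i,k}$ with convolution by $(-1)^{\langle\alpha_i,v\rangle}c_1(\mathcal L)^k\cap[\mathfrak P]$, and $x^-_{i,k}$ with its adjoint.

We use two known results.
\begin{itemize}
\item[(G1)] The operators \eqref{eq:hecke} satisfy the relations of $Y$ \cite{Va}. The restriction to $\gh$ is Nakajima's integrable action of level $r$.
\item[(G2)] The module $\HH_w$ is generated by $\vac$. See \cite[Proposition 12.3.1]{N01} in K-theory and \cite{SV2} in cohomology.
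\end{itemize}
As the form is nondegenerate, (G2) shows that $\HH_w$ is the irreducible highest weight $Y$-module with Drinfeld polynomials $\prod_{a_p\in W_i}(u-a_p-\varepsilon)$. Expanding the last formula of \eqref{eq:hecke} gives
\begin{equation}\label{eq:c1}
\tilde\xi_i=c_1(W_i)-\sum_jC_{ij}\,c_1(V_j)\ ,\qquad b_0=\sum_i\delta_i\,c_1(W_i)\ .
\end{equation}

\section{Representations of $\Wc_r$}\label{sec:reps}

\subsection{Overview}

By Lemma \ref{lem:J}, the space $\HH_w$ carries operators $y_m$ and $S(y)_m$. They are determined by \eqref{eq:xS} and by
\[
S(\xi_i)_0=c_1(W_i)-\sum_jC_{ij}\,c_1(V_j)+\hbar\,Q(\xi_i)\qquad(i=1,\dots,n)\ ,
\]
and they preserve the non-localized cohomology.

\begin{theorem}\label{thm:action}
For every $w$ of rank $r$, these operators make $\HH_w$ an irreducible $\Wc_r$-module. If $w$ is the sum of the characters $R_{j_1},\dots,R_{j_r}$, then
\begin{equation}\label{eq:fock}
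\HH_w\cong\bigotimes_{p=1}^r\big(\Fc_{a_p+\hbar\rho_p}\otimes\Vc_{j_p}\big)\ .
\end{equation}
In general $\HH_w$ is a subquotient of a module \eqref{eq:fock} with special parameters, taken with respect to a suitable lattice.
\end{theorem}

Irreducibility is immediate, because a subspace stable under all $y_m$ and $S(y)_m$ is stable under the $\tilde\xi_i$, hence under $Y$. The operators $S(\xi_i)_0$ are self-adjoint, so the intersection form is the contravariant form of the module. The substance of the theorem is that the fields satisfy all the relations of $\Wc_r$. We prove this in three steps.

\subsection{Rank one}

\begin{proposition}\label{prop:rankone}
If $w$ is the character $R_j$, then $\HH_w\cong\Fc_a\otimes\Vc_j$ and $S(y)=b\,y$.
\end{proposition}

\begin{proof}
The module is integrable of level one, with weights congruent to $\Lambda_j$. So $\HH_w=M\otimes\Vc_j$, and the $b_m$ act on $M$.

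The operators $T(y)_m=S(y)_m-\sum_lb_ly_{m-l}$ satisfy \eqref{eq:xT}. To show that they vanish it is therefore enough to consider matrix elements between two $\gh$-highest weight vectors. These are zero unless $y\in\tf$. The space $\tf$ is spanned by the images of the $\xi_i$ with $i\ne j$. For such a $y$, the operator $T(y)_m$ is the commutator of $x_i^+$ with another mode of $T$, and both $x_i^+$ and $x_i^-$ kill the highest weight vectors. Hence $T=0$.

It remains to compute $[b_l,b_m]$. The operators $S(h)_0-\hbar Q(h)$, $h\in\tf$, commute with each other, being linear combinations of the $\tilde\xi_i$. Conjugate them by a translation in the affine Weyl group. This changes $S(h)_0$ by a multiple of the scalar $b_0$, and replaces the set of positive roots in $Q(h)$ by its translate.

Fix a weight space. On it the term of $Q(h)$ attached to $\alpha+m\delta$ equals its normally ordered form up to a scalar, and that form vanishes for large $|m|$. For a suitable translation, the translated positive roots with bounded $|m|$ are exactly those with $\alpha$ a positive root of $\g$. By (L2), we conclude that the operators
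\[
\mathsf D(h)=\sum_{m\neq0}b_{-m}h_m-\frac\hbar2\sum_{\alpha>0}\alpha(h)\sum_{m>0}\alpha_{-m}\alpha_m
\]
commute. Here and below $\alpha,\beta$ run over the positive roots of $\g$, viewed in $\tf$.

Let $h,h'$ be distinct elements of an orthonormal basis of $\tf$. In $[\mathsf D(h),\mathsf D(h')]$ the terms linear in $b$ cancel, because $\sum_\alpha\alpha(h)\alpha(h')\alpha$ is symmetric in $h,h'$. What remains is
\[
\sum_{l,m\neq0}[b_{-l},b_{-m}]\,h_lh'_m+\frac{\hbar^2}{4}\sum_{\alpha,\beta>0}\alpha(h)\beta(h')(\alpha,\beta)\sum_{m>0}m\,\big(\alpha_{-m}\beta_m-\beta_{-m}\alpha_m\big)=0\ .
\]
By (L1) the coefficient of each oscillator monomial vanishes. So $[b_l,b_m]=0$ if $l+m\ne0$. Taking the coefficient of $h_{-m}h'_m$ and summing over all pairs $h\neq h'$ gives
\[
n(n-1)\,[b_m,b_{-m}]=-\frac{\hbar^2m}{4}\sum_{\alpha,\beta>0}(\alpha,\beta)\big(4-(\alpha,\beta)^2\big)=-\frac{3\hbar^2m}{4}\sum_{\alpha\ne\beta}(\alpha,\beta)\ .
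\]
By the Freudenthal--de Vries formula the last sum is $\frac13\cox\dim\g-n\cox=\frac13n\cox(\cox-2)$. Thus $[b_m,b_{-m}]=m\kappa$ by \eqref{eq:numerology}. Irreducibility now gives $M=\Fc_a$.
\end{proof}

The cubic form $\sum_{\alpha>0}\alpha^3$ in $\mathsf D(h)$ is the one which describes the equivariant cohomology ring of the minimal resolution in \cite{BG}.

\subsection{Abelian holonomy}

Let $w$ be abelian, and let $N$ be the tensor product of the $r$ modules of Proposition \ref{prop:rankone}, with the action \eqref{eq:coproduct}. For $h\in\tf$ the operator $S(h)_0$ acts on $N$ by
\[
\sum_p(b^ph^p)_0+\frac\hbar2\sum_{p<q}\ \sum_{\alpha>0\ \mathrm{real}}\alpha(h)\big(x_\alpha^{+,p}x_\alpha^{-,q}-x_\alpha^{-,p}x_\alpha^{+,q}\big)\ .
\]
Since $(\partial h)_0=-h_0$, this is the zero mode of \eqref{eq:miura} after shifting $b_0^p$ by $\hbar\rho_p$. Both families of operators satisfy \eqref{eq:xS}, so they coincide. Thus $N$ is the right-hand side of \eqref{eq:fock}.

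Consider the vectors of $N$ whose weights differ from the highest weight by multiples of $\alpha_i$. On them \eqref{eq:coproduct} reduces to the coproduct of the Yangian of $\mathfrak{sl}_2$, for which Drinfeld polynomials are multiplicative \cite{CP}. So the highest weight vector of $N$ has the same Drinfeld polynomials as $\vac\in\HH_w$, and $\HH_w$ is a subquotient of $N$. The fixed locus of the framing torus in $\coprod_v\Mc(v,w)$ is the product of the rank one spaces. Hence $\HH_w$ and $N$ have the same character, and $\HH_w\cong N$.

\subsection{Non-abelian holonomy}

\begin{lemma}\label{lem:instanton}
Let $R$ be an irreducible representation of $\Gamma$ with $\dim R>1$. There is a $\Gamma\times\C^*$-equivariant vector bundle on $\PP^2$ which equals $R\otimes\Oc$ on $\C^2$ and is trivial on $\ell_\infty$, with holonomy a sum of irreducible representations of dimension less than $\dim R$.
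\end{lemma}

\begin{proof}
Every representation of $\Gamma$ occurs in the polynomial ring of $\C^2$. So there is a nonzero equivariant map $\Oc_{\PP^1}(-d)\to R\otimes\Oc_{\PP^1}$. Its saturation is an equivariant line subbundle $F_1$, of negative degree because $R$ is irreducible.

As $\Gamma$ is finite, the quotient by $F_1$ splits equivariantly into bundles $R'\otimes\Oc(d')$ with $R'$ irreducible. All the $d'$ are nonnegative, since the quotient is globally generated. Ordering the summands by degree, we get an equivariant filtration $F_1\subset\dots\subset F_s=R\otimes\Oc_{\PP^1}$ with
\[
F_p/F_{p-1}\cong R'_p\otimes\Oc(d_p)\ ,\qquad d_1\le\dots\le d_s\ ,\qquad\dim R'_p<\dim R\ .
\]
Let $\pi\colon\PP^2\setminus\{0\}\to\PP^1$ be the projection from the origin. The sheaf
\[
\sum_p\pi^*F_p(-d_p\,\ell_\infty)\ \subset\ R\otimes\Oc(-d_1\ell_\infty)
\]
equals $R\otimes\Oc$ away from $\ell_\infty$, so it extends over the origin. Because the $d_p$ increase, it has a filtration with quotients $R'_p\otimes\pi^*\Oc(d_p)(-d_p\ell_\infty)\cong R'_p\otimes\Oc$ on $\PP^2\setminus\{0\}$. It is therefore locally free. Its restriction to $\ell_\infty$ is an extension of trivial bundles, hence trivial.
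\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:action}]
We use induction on the largest dimension of an irreducible summand of $w$. The abelian case was treated above. Otherwise apply Lemma \ref{lem:instanton} to each summand of dimension greater than one, keep the trivial bundle for the others, and take the direct sum. This gives a point $P\in\Mc(v',w')$, where $w'$ has rank $r$ and satisfies the induction hypothesis.

The torus $\mathsf T$ of $w$ acts on this bundle by dilations and by scaling the summands. So there is a homomorphism $\mathsf T\to\mathsf T'$ to the torus of $w'$ whose image fixes $P$, and we can normalize it so that $U_i|_P=\tau W_i$. Put
\[
N=\bigoplus_vH^*_{\mathsf T'}\big(\Mc(v,w')\big)\otimes_{\C[\varepsilon,a']}\C(\varepsilon,a)\ .
\]
This is a specialization of a $\Wc_r$-stable lattice in $\HH_{w'}$. Hence the operators of Lemma \ref{lem:J} make it a $\Wc_r$-module.

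Restriction to $P$ is a nonzero linear form on $N$. At $P$ the functions $\Ys_i$ are, up to sign, the Drinfeld polynomials of $\HH_w$. By \eqref{eq:hecke} the form kills the image of every $x^-_{i,k}$, and it is an eigenvector of the $\xi_{i,k}$ with the same eigenvalues as $\vac\in\HH_w$. So $\HH_w$ is a subquotient of the contragredient dual of $N$. Being self-dual, it is a $Y$-subquotient of $N$.

The operators of Lemma \ref{lem:J} are compatible with subquotients. Therefore they define a $\Wc_r$-module structure on $\HH_w$. The last claim of the theorem follows by the same induction.
\end{proof}

We write $\HH_w=\Fc\otimes\HH_w^\circ$, where $\Fc$ is the Fock space of $b$. Adding a common constant to all the $a_p$ changes $J$ by a multiple of $\ev$. This shifts $b_0$ and leaves the $\Wc_r^\circ$-module $\HH_w^\circ$ unchanged.

\section{Chiral vertex operators for $\Wc_r$}\label{sec:vertex}

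\subsection{Ext bundles}

Let $w,w'$ be two holonomies of rank $r$, with weights $a,a'$. We assume that no difference $a'_q-a_p$ lies in $\Z\varepsilon$. For example, $a$ and $a'$ can be independent, or $a'=a+\mu$ for a mass $\mu$. Primes refer to $w'$, and we put
\[
\nu=(b_0'-b_0)/r\ .
\]
The vector bundle on $\Mc(v,w)\times\Mc(v',w')$ with fibres $\Ext^1_\Gamma(E,E'(-\ell_\infty))$ has class
\[
\Eb=\sum_i\big(U_i^*\,V_i'+\tau^{-1}\,V_i^*\,W_i'\big)\ .
\]
The class $\Ns=(-1)^{v\cdot w'+\langle v',v\rangle}\eu(\Eb)$ is invertible after localization. The \emph{Ext operator} $\Ws$ is defined by $\Ws g=\langle\Ns,g\rangle$, where the pairing is taken on the first factor. Let $\Ws^\gamma$ be its component with $v'-v=\gamma$.

The component $\Ws^\gamma$ preserves the first Chern class when $C\gamma=w'-w$. If $w'-w\in C\Z^I$, then these $\gamma$ form one coset of $\Z\delta$, and we define
\[
\Vs(z)=\sum_{C\gamma=w'-w}(\varsigma z)^{\gamma_0}\,\Ws^\gamma\ .
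\]
The sign $\varsigma$ depends only on $w$ and $w'$, and is fixed in the proof of Proposition \ref{prop:relations}. Put
\[
\mathsf B_\nu(z)=\exp\Big(\frac{\nu}{\kappa}\sum_{m>0}\frac{z^m}{m}\,b_{-m}\Big)\exp\Big(\frac{\hbar-\nu}{\kappa}\sum_{m>0}\frac{z^{-m}}{m}\,b_{m}\Big)\ .
\]

\begin{theorem}\label{thm:main}
The space of semi-degenerate fields of momentum $\nu$ from $\HH^\circ_w$ to $\HH^\circ_{w'}$ is one-dimensional if $w'-w\in C\Z^I$, and zero otherwise. In the first case
\[
\Vs(z)=\mathsf B_\nu(z)\otimes\Phi(z)
\]
for a nonzero element $\Phi$ of this space.
\end{theorem}

For $r=1$ the field $\Phi$ is the identity, and $\mathsf B_\nu$ is the bosonic exponential of \cite{PSS} with $k$ replaced by $|\Gamma|$, up to the sign convention for $\varepsilon$.

\subsection{Commutation relations}

For a class $\phi$ on the product, let $\Ws[\phi]$ be the operator with kernel $\phi\,\Ns$.

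\begin{lemma}\label{lem:ward}
For all $i\in I$ and $k\ge0$,
\begin{align}
\Ws\,x^-_{i,k}-x^-_{i,k}\,\Ws&=\Ws\Big[\oint u^k\,\frac{\Ys'_i(u+\hbar)}{\Ys_i(u)}\Big]\ ,\label{eq:wardminus}\\
x^+_{i,k}\,\Ws-\Ws\sum_{l=0}^k\binom kl\hbar^{k-l}x^+_{i,l}&=\Ws\Big[\oint u^k\,\frac{\Ys_i(u)}{\Ys'_i(u)}\Big]\ .\label{eq:wardplus}
\end{align}
\end{lemma}

\begin{proof}
Adding a line bundle $\mathcal L$ with $c_1(\mathcal L)=u$ to $V_i'$ changes $\Eb$ by $U_i^*\mathcal L$. Adding it to $V_i$ changes $\Eb$ by $\tau^{-2}\mathcal L^*U'_i$. With our signs, $\Ns$ is multiplied by $\Ys_i(u)$ in the first case and by $\Ys'_i(u+\hbar)$ in the second.

The zeros and poles of $\Ys_i$, and the eigenvalues of $c_1(\mathcal L)$ on the Hecke correspondence, lie in $\mathsf A=\{a_p\}+\Z\varepsilon$. A rational function without poles in $\mathsf A$ can be approximated to any order by a polynomial at finitely many of its points. So \eqref{eq:hecke} remains valid for such functions if $\oint$ is replaced by the sum of the residues in $\mathsf A$. The same holds for the set $\mathsf A'$, which is disjoint from $\mathsf A$.

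By adjointness, the kernel of $\Ws x^-_{i,k}$ is obtained by applying $x^+_{i,k}$ to $\Ns$ on the first factor. It is $\Ns$ times the sum of the residues of $u^k\,\Ys'_i(u+\hbar)/\Ys_i(u)$ in $\mathsf A$. The kernel of $-x^-_{i,k}\Ws$ is $\Ns$ times the sum of the residues of the same function in $\mathsf A'$. This gives \eqref{eq:wardminus}.

In the same way, $x^+_{i,k}\Ws$ is given by the residues of $u^k\,\Ys_i(u)/\Ys'_i(u)$ in $\mathsf A'$, and $-\Ws x^+_{i,l}$ by those of $u^l\,\Ys_i(u+\hbar)/\Ys'_i(u+\hbar)$ in $\mathsf A$. Shifting $u$ in the latter gives \eqref{eq:wardplus}.
\end{proof}

\begin{proposition}\label{prop:relations}
For a suitable sign $\varsigma$, the series $X(z)=\Vs(z)$ satisfies
\begin{itemize}
\item[(a)] $[x,X(z)]=0$ for $x\in\gh$,
\item[(b)] $[J(\ell)-z\,J(t^{-1}\ell)\,,\,X(z)]=\hbar\,\ev(\ell)\,X(z)$ for $\ell\in\Lf_1$,
\item[(c)] $[x^-_{i,1},[x^-_{i,1},X(z)]]=0$ for $i=1,\dots,n$.
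\end{itemize}
\end{proposition}

\begin{proof}
Let $C\gamma=w'-w$. On the component $\gamma+\beta$, the ratios in \eqref{eq:wardminus} and \eqref{eq:wardplus} have leading terms
\[
(-1)^{\langle\alpha_i,\gamma+\beta\rangle}\,u^{-(\beta,\alpha_i)}\qquad\text{and}\qquad(-1)^{\langle\alpha_i,\gamma+\beta\rangle}\,u^{(\beta,\alpha_i)}
\]
at infinity. Taking $k=0$, with $\beta=\alpha_i$ in the first identity and $\beta=-\alpha_i$ in the second, gives (a). Taking $k=1$ and $\beta=\alpha_i,2\alpha_i$ in \eqref{eq:wardminus} gives
\[
[x^-_{i,1},\Ws^\gamma]=\pm\Ws^{\gamma+\alpha_i}\ ,\qquad[x^-_{i,1},\Ws^{\gamma+\alpha_i}]=0\ ,
\]
which proves (c).

For (b), choose nodes $i_1,\dots,i_{\cox-1}$ such that the partial sums $\beta_p=\alpha_{i_1}+\dots+\alpha_{i_p}$ are roots and $\beta_{\cox-1}=\theta$. Then $(\beta_p,\alpha_{i_p})=1$ for $p>1$. Repeated use of \eqref{eq:wardminus}, and one use of \eqref{eq:wardplus}, give
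\begin{align*}
\ad x^-_{i_{\cox-1}}\cdots\ad x^-_{i_2}\,\ad x^-_{i_1,1}\ \Ws^\gamma&=\pm\Ws^{\gamma+\theta}\ ,\\
[x^+_{0,1},\Ws^{\gamma+\delta}]-\hbar\,\Ws^{\gamma+\delta}x^+_0&=\pm\Ws^{\gamma+\theta}\ .
\end{align*}
By (a) and Lemma \ref{lem:J}, the first left-hand side is $\pm[S(f_\theta)_0,\Ws^\gamma]$, and $x^+_{0,1}$ may be replaced by $S(f_\theta)_1$ in the second. Hence
\[
[S(f_\theta)_1,\Ws^{\gamma+\delta}]-\hbar\,x_0^+\,\Ws^{\gamma+\delta}=\varsigma\,[S(f_\theta)_0,\Ws^\gamma]\ .
\]
The sign $\varsigma$ depends on $\gamma$ only through $(-1)^{\langle\delta,\gamma\rangle}$. It is constant on $\gamma+\Z\delta$, since $\langle\delta,\delta\rangle=0$.

This proves (b) for $\ell=f_\theta tu$. Both sides of (b) are $\gh$-equivariant in $\ell$, and this vector generates $\Lf_1$.
\end{proof}

\begin{remark}
The other components of $\Ws$ are determined by $\Vs$. A nonzero element $\beta$ of the root lattice of $\g$ has $\beta_i\,(\beta,\alpha_i)>0$ for some $i$. Lemma \ref{lem:ward} with $k=|(\beta,\alpha_i)|-1$ then expresses $\Ws^{\gamma+\beta}$ through a component with smaller $\sum|\beta_i|$.
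\end{remark}

\subsection{The null vector}

\begin{proposition}\label{prop:translation}
A homogeneous series $X(z)$ from $\HH_w$ to $\HH_{w'}$ satisfies \textup{(a)--(c)} if and only if $X(z)=\mathsf B_\nu(z)\otimes\Phi(z)$, with $\Phi$ semi-degenerate of momentum $\nu$.
\end{proposition}

\begin{proof}
By homogeneity we may set $z=1$ and write $X=X(1)$. Assume (a). Since $[b_0,X]=r\nu X$, relation (b) for the central elements $\ell=c_{1,m}$ says that
\begin{equation}\label{eq:bX}
[b_m,X]=r\nu\,X\quad(m\ge0)\ ,\qquad[b_m,X]=r(\nu-\hbar)\,X\quad(m<0)\ .
\end{equation}
As $[b_m,b_{-m}]=mr\kappa$, this is equivalent to a factorization $X=\mathsf B_\nu\otimes\Phi$. Then (a) becomes (P1). Equation \eqref{eq:bX} gives $[(by)_m-(by)_{m-1},X]=r\hbar\,y_mX$. So the rest of (b) says that $[T(y)_m,X]$ is independent of $m$, which is (P2).

It remains to show that, given (a) and (b), condition (c) is equivalent to (P3). Let $f=x_i^-$, $\mathsf f=x^-_{i,1}$, and put
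\[
\Theta=[T(f)_m,X]\ ,\qquad f_+=\sum_{l>0}f_l\ ,\qquad f_-=\sum_{l\le0}f_l\ ,\qquad Z=\nu f_-+(\nu-\hbar)f_+\ .
\]
The modes $f_l$ commute with each other, with $X$ and with $\Theta$. We have $[h_l,\Theta]=-2\Theta$, and $\Theta$ also satisfies \eqref{eq:bX}.

Commuting $S(h)_0=\tilde\xi_i+\hbar Q(h)$ with $f$ gives
\begin{equation}\label{eq:f}
\mathsf f=S(f)_0+\frac\hbar2\Big(\sum_{l\ge0}f_{-l}h_l-\sum_{l>0}h_{-l}f_l\Big)+\cdots\ .
\end{equation}
The omitted terms come from the roots with $(\alpha,\alpha_i)=\pm1$. They are products of root vectors whose roots have scalar product $-1$ with $\alpha_i$, so they commute with $f_l$, $X$ and $\Theta$. From \eqref{eq:bX} and \eqref{eq:f} we obtain
\begin{gather*}
[\mathsf f,f_\pm]=\pm\hbar f_\pm^2\ ,\qquad[\mathsf f,X]=\Theta+ZX\ ,\\
[\mathsf f,\Theta]=[T(f)_0,\Theta]+Z\Theta+\hbar(f_+-f_-)\Theta\ .
\end{gather*}
Moreover
\begin{align*}
2Z+\hbar(f_+-f_-)&=(2\nu-\hbar)\,f(1)\ ,\\
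Z^2+\hbar\big((\nu-\hbar)f_+^2-\nu f_-^2\big)&=\nu(\nu-\hbar)\,f(1)^2\ .
\end{align*}
Hence the non-local terms cancel, and $[\mathsf f,[\mathsf f,X]]=\mathsf R_0$, where
\[
\mathsf R_l=[T(f)_l,\Theta]+(2\nu-\hbar)\,f(1)\,\Theta+\nu(\nu-\hbar)\,f(1)^2X\ .
\]
Condition (P3) is $\mathsf R_{-1}=0$. Since $[h_m,\mathsf R_l]=-2\mathsf R_l-2\mathsf R_{l+m}$, the vanishing of one $\mathsf R_l$ is equivalent to the vanishing of all.
\end{proof}

\subsection{Uniqueness}

\begin{lemma}\label{lem:weyl}
Let $N$ be an $\Lf$-module generated by a vector $\mathbf 1$ which is killed by $\gh$, by $(t-1)\Lf_1$, by $(fu)^2$, and by all $c_{k,0}$. Then $\Lf$ acts through the map $\Lf\to\g[u]$, $t\mapsto1$, and $N$ is a quotient of the $\g[u]$-module $\Vc_0$ of \textup{(L3)}.
\end{lemma}

\begin{proof}
By (L3), $U(\g[u])\mathbf 1$ is a quotient of $\Vc_0$. We show by induction on $k\ge1$ that $(t-1)\Lf_k$ kills $\mathbf 1$. This implies that all $c_{k,m}$ kill $\mathbf 1$.

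Let $k\ge2$. The identity $f(z)^2=0$ gives
\[
\sum_{j=1}^{k-1}(fu^j)(fu^{k-j})\,\mathbf 1=0\ .
\]
Apply the element $e\,(t-1)$ of $\gh$, which kills $\mathbf 1$. Its commutator with $fu^j$ is $h\,(t-1)u^j+c_{j,1}$, which kills $\mathbf 1$ by induction. Moving this commutator to the right, we are left with
\[
-2(k-1)\ f\,(t-1)u^k\ \mathbf 1=0\ .
\]
The annihilator of $\mathbf 1$ in $\Lf_k$ is a $\gh$-submodule, so it contains $(t-1)\Lf_k$.

Thus the kernel of $\Lf\to\g[u]$ kills $\mathbf 1$. It is an ideal, so it kills $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first bound the dimension of the space of solutions $X=X(1)$ of (a)--(c). The algebra $\mathcal A=Y\otimes Y^{\mathrm{op}}$ acts on such operators by $(y\otimes y')X=yXy'$. In the presence of (a), we may replace $J(\ell)$ by $\tilde\ell\in Y$ in (b). So (a)--(c) say that $X$ is killed by a left ideal $\mathcal I\subset\mathcal A$. The generators of $\mathcal I$ have symbols
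\[
\ad\gh\ ,\qquad\ad\big((t-1)\Lf_1\big)\ ,\qquad\ad(x_i^-u)^2\ .
\]

Let $\mathcal J$ be the right ideal generated by $x^-_{i,k}\otimes1$, by $1\otimes x^+_{i,k}$, and by the differences between $\xi_{i,k}\otimes1$, $1\otimes\xi_{i,k}$ and their vacuum eigenvalues. The linear form $y\otimes y'\mapsto\langle0|yXy'\vac$ vanishes on $\mathcal I+\mathcal J$, and it determines $X$ by (G2). So it suffices to bound $\dim\mathcal A/(\mathcal I+\mathcal J)$.

The associated graded space is a quotient of $U(\Lf\oplus\Lf)$ by the left and right ideals generated by the symbols. Write $\Lf=\Lf^-\oplus\Lf^0\oplus\Lf^+$, where the summands are generated by the $x^-_{i,k}$, the $\xi_{i,k}$ and the $x^+_{i,k}$. Then $\Lf\oplus\Lf$ is the sum of the diagonal and the subalgebra $(\Lf^-+\Lf^0)\oplus(\Lf^0+\Lf^+)$. By the Poincar\'e--Birkhoff--Witt theorem, our quotient is spanned by the enveloping algebra of the diagonal.

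The diagonal copy of $\Lf^0$ lies in both subalgebras, and it contains the central elements $c_{k,0}$. So the associated graded space is a quotient of
\[
N\Big/\sum_{i,k}\big(\xi_{i,k}-\delta_{k,0}\,(w'_i-w_i)\big)N\ ,
\]
with $N$ as in Lemma \ref{lem:weyl}. By that lemma, this is a quotient of the space of $u\tf[u]$-coinvariants in one $\tf$-weight space of $\Vc_0$. By (L1) it has dimension at most one, and it vanishes unless $w'-w\in C\Z^I$. Proposition \ref{prop:translation} transfers this bound to semi-degenerate fields.

Now let $w'-w\in C\Z^I$. Modulo $\delta$, the weights of an integrable highest weight module of positive level fill a coset of the root lattice. So there is a nonempty $\Mc(v',w')$ with $w'-Cv'=w$. As $\Ns$ is invertible, $\Vs(z)\vac\neq0$. Propositions \ref{prop:relations} and \ref{prop:translation} complete the proof.
\end{proof}

\section{$\mathcal N=2$ gauge theories on $\C^2/\Gamma$}\label{sec:gauge}

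\subsection{Pure gauge theory}

Fix $w$ and $\lambda$. The partition function and the Gaiotto state are
\[
Z_\lambda(\qs)=\sum_{w-Cv=\lambda}\qs^{v_0}\int_{\Mc(v,w)}1\ ,\qquad G_\lambda=\sum_{w-Cv=\lambda}\big[\Mc(v,w)\big]\ .
\]
Vanishing first Chern class corresponds to $\lambda=r\Lambda_0=(r,0,\dots,0)$.

Let $\mathcal U_{d,m}$ be the $\C$-span of the monomials in the modes $y_l$ and $S(y)_l$ which have exactly $d$ factors $S$ and whose indices add up to $m$. A vector $G$ in the completion of $\HH_w$ is a \emph{Whittaker vector} if
\[
\mathcal U_{d,m}\,G=0\quad\text{for }d<rm\ ,\qquad\mathcal U_{rm,m}\,G\subset\C\,G\ .
\]
For $r=1$ such a vector is a coherent state of $b$. For $r=2$, formula \eqref{eq:SS} shows that it is an eigenvector of $L_1$ killed by $L_2$, as in \cite{Ga}.

Fix opposite root vectors $e,f$ and put
\[
e^{[d]}_m=\big(\tfrac12\ad S(h)_0\big)^d\,e_m\ ,\qquad P_{d,m}=[f_1,e^{[d]}_{m-1}]-[f_0,e^{[d]}_m]\ \in\ \mathcal U_{d,m}\ .
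\]

\begin{theorem}\label{thm:pure}
One has $Z_\lambda(\qs)=\pm\big\langle G_\lambda,((-1)^r\qs)^{v_0}G_\lambda\big\rangle$. Moreover:
\begin{enumerate}
\item The state $G_{r\Lambda_0}$ is a Whittaker vector.
\item If $w=r\Lambda_0$, then a Whittaker vector is determined by its vacuum component and by the eigenvalue of $P_{r,1}$. For $G_{r\Lambda_0}$ this eigenvalue is a nonzero complex number.
\item Let $\lambda\in w+C\Z^I$ be dominant, and let $\Vs$ act from $\HH_\lambda$ to $\HH_w$. Shift all framing weights of $\HH_\lambda$ by $-M$. Then, for an integer $c$,
\[
G_\lambda=\lim_{M\to\infty}M^{-c}\,\Vs(\varsigma M^{-r})\vac\ .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
The formula for $Z_\lambda$ follows from $D(v+\delta)=D(v)+r$.

(1) Give $H^{2k}_{\mathsf T}(\Mc(v,w))$ the degree $k-D(v)$. Then $y_l$ has degree zero and $S(y)_l$ has degree one. Let $A\in\mathcal U_{d,m}$ be a monomial of $\tf$-weight $\eta$, and let $w-Cv=r\Lambda_0$. The operator $A$ lowers $D$ by $rm+\frac12(\eta,\eta)$. So $A[\Mc(v,w)]$ is a non-localized class of cohomological degree $2(d-rm)-(\eta,\eta)$. For $d\le rm$ it vanishes, unless $d=rm$ and $\eta=0$.

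In that case it has degree zero and can be computed modulo $\hbar$. By Lemma \ref{lem:J} we may then replace $A$ by a fixed polynomial in the $x^\pm_{i,k}$. Iterating \eqref{eq:hecke} expresses the result as a universal polynomial in the coefficients of the $\Ys_i$. Its degree zero part is a number which depends on $v$ only through $\lambda$ and the sign $(-1)^{\langle m\delta,v\rangle}$. Neither changes under $v\mapsto v+\delta$.

(2) It suffices to show that a homogeneous vector $g$ is a multiple of $\vac$ if it is killed by $\mathcal U_{d,m}$ for $d<r$, and by $P_{d,m}$ for $d\le r$, whenever $m\geq1$. This applies to the lowest component of the difference of two Whittaker vectors. It also shows that the eigenvalue for $G_{r\Lambda_0}$ is nonzero.

In the realization \eqref{eq:fock}, $S(h)_0$ is the sum of $\sum_pa_ph^p_0$ and an operator independent of $a$. Clear denominators in $g$, and let $\bar g$ be its top homogeneous part in $a$. The top part of $e^{[d]}_m$ is $\sum_pa_p^de_m^p$. Using the adjoint action of $\g$ and the Vandermonde determinant, we get $y^p_m\bar g=0$ for all $y$, $p$ and $m\ge1$. So $\bar g$ involves only the vacuum vector of $\Vc_0^{\otimes r}$.

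The top part of $P_{d,m}$ is $d\sum_pa_p^{d-1}b^p_m$ plus an expression in the currents alone. The latter lowers the degree and so kills $\bar g$. Hence $b^p_m\bar g=0$ for all $p$ and $m\geq1$, and $g$ has degree zero.

(3) On $\Mc(0,\lambda)\times\Mc(v,w)$ the kernel $\Ns$ is a monic polynomial in $M$ of degree $\lambda\cdot v=rv_0+c$.
\end{proof}

\subsection{Linear and cyclic quivers}

Take holonomies $w^1,\dots,w^N$ of rank $r$ with independent framing weights, and a vector $\lambda$ with $w^p-\lambda\in C\Z^I$ for all $p$. We sum over the $v^p$ with $w^p-Cv^p=\lambda$, so that all gauge nodes have the same first Chern class. When all the holonomies are equal, the integrands below then have degree equal to the dimension. Write $\Eb_p$ for the Ext bundle from node $p$ to node $p+1$, and $\nu_p$, $\Phi_p$ for the corresponding data of Theorem \ref{thm:main}.

For the linear quiver, assume that $\lambda$ is dominant. Add two flavour nodes with $w^0=w^{N+1}=\lambda$ and $v^0=v^{N+1}=0$, whose framing weights are the masses. For the cyclic quiver, identify node $N+1$ with node $1$, after shifting its weights by a mass. The partition functions are
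\[
Z^{\mathrm{lin}}_\lambda=\sum_{(v^p)}\ \prod_{p=1}^N\qs_p^{v_0^p}\int\prod_{p=0}^{N}\eu(\Eb_p)\ ,\qquad
Z^{\mathrm{cyc}}_\lambda=\sum_{(v^p)}\ \prod_{p=1}^N\qs_p^{v_0^p}\int\prod_{p=1}^{N}\eu(\Eb_p)\ ,
\]
with integrals over $\prod_{p=1}^N\Mc(v^p,w^p)$.

\begin{theorem}\label{thm:quiver}
Up to an overall sign, and for a suitable choice of signs in $\qs_p=\pm z_{p-1}/z_p$,
\begin{align*}
Z^{\mathrm{lin}}_\lambda&=\prod_{0\le p<q\le N}\Big(1-\frac{z_p}{z_q}\Big)^{r\nu_p(\nu_q-\hbar)/\kappa}\ \langle0|\,\Phi_N(z_N)\cdots\Phi_0(z_0)\,\vac\ ,\\
Z^{\mathrm{cyc}}_\lambda&=\Tr_{\Fc}\big(\qs^{v_0}\,\mathsf B_{\nu_N}(z_N)\cdots\mathsf B_{\nu_1}(z_1)\big)\ \Tr_{\HH^\circ_{w^1}[\lambda]}\big(\qs^{v_0}\,\Phi_N(z_N)\cdots\Phi_1(z_1)\big)\ .
\end{align*}
In the second formula $z_0=\qs z_N$, and $[\lambda]$ denotes the $\tf$-weight space determined by $\lambda$.
\end{theorem}

\begin{proof}
Composing the kernels $\Ns$ expresses the two series, up to signs, as the vacuum expectation value and the trace of a product of operators $\Vs$. Write $v^p=v_*^p+k_p\delta$. The exponents of the signs in $\Ns$, in the form and in $\Vs$ are affine functions of the $k_p$, because $\langle\delta,\delta\rangle=0$. So the signs can be absorbed as stated. Now apply Theorem \ref{thm:main}. In the linear case, normal ordering the $\mathsf B_{\nu_p}$ with $[b_m,b_{-m}]=mr\kappa$ gives the prefactor.
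\end{proof}

By irreducibility, $v_0$ differs from $L_0$ by a constant. So the last factors are conformal blocks of $\Wc_r^\circ$, and they are determined by Definition \ref{def:primary} up to normalization. For the $\mathcal N=2^*$ theory with adjoint mass $\nu$ the signs cancel, and we find
\[
Z^{\mathrm{cyc}}_\lambda=\prod_{m\ge1}(1-\qs^m)^{r\nu(\nu-\hbar)/\kappa-1}\ \Tr_{\HH_w^\circ[\lambda]}\big(\qs^{v_0}\,\Phi(1)\big)\ .
\]

\subsection{The minimal resolution}

So far we have used the stability condition $\vartheta^+=(1,\dots,1)$. The same formulas define $\Eb$ and the partition functions for the quiver varieties $\Mc_\vartheta(v,w)$ of any generic $\vartheta$ with $\vartheta\cdot\delta>0$. By \cite{N07}, the moduli spaces of framed torsion free sheaves on the minimal resolution of $\C^2/\Gamma$ are obtained when $\vartheta$ is close to the hyperplane $\vartheta\cdot\delta=0$.

\begin{theorem}\label{thm:chamber}
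The series $Z_\lambda$, $Z^{\mathrm{lin}}_\lambda$ and $Z^{\mathrm{cyc}}_\lambda$ do not depend on $\vartheta$.
\end{theorem}

\begin{proof}
Some element $\sigma$ of the affine Weyl group takes $\vartheta$ into the chamber of $\vartheta^+$. The reflection functors \cite{N03} give equivariant isomorphisms $\Mc_\vartheta(v,w)\cong\Mc(\sigma*v,w)$, where $*$ is induced by the action of $\sigma$ on weights.

A simple reflection, taken in one of its two directions, adds $\Delta=\tau^{-2}U_i$ to the class of $V_i$. Applied to both factors, it changes $\Eb$ by
\[
U_i^*\,\Delta'+\tau^{-2}\,\Delta^*\,U'_i-(1+\tau^{-2})\,\Delta^*\Delta'=0\ .
\]
If both factors have the same $\lambda$, it changes the sign in $\Ns$ by $(-1)^{\lambda_i\langle\alpha_i,v+v'\rangle}$. These signs cancel along the quiver.

Each coefficient of $Z^{\mathrm{cyc}}_\lambda$ for $\vartheta^+$ is a trace of a product of components of the operators $\Vs$ over a weight space. By the above, the coefficient for $\vartheta$ is the trace of the same product over the $\sigma$-translate of that space. The two traces agree, since $\Vs$ commutes with $\gh$ and hence with the standard lift $\dot\sigma$ of $\sigma$.

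The linear case is the same. Here we also use that $\dot\sigma$ is orthogonal, so it takes $\vac$ to the class of the point $\Mc(\sigma*0,\lambda)$ up to a sign, which is the same at both ends. Finally, $Z_\lambda$ is obtained from the $\mathcal N=2^*$ theory by taking leading coefficients in the mass.
\end{proof}

\appendix

\section{The conformal vector}\label{app:conformal}

We prove Proposition \ref{prop:conformal}. The central charge of $L$ is $r(n+1)-12\hbar^2\kappa^{-1}\sum\rho_p^2$, which is the stated value.

For two equivariant maps $P,P'$ from $\g$ to the vectors of weight two, put
\[
P*P'=\sum_AP(x_A)_{(1)}P'(x_A)\ .
\]
Let $\Omega^{pq}=\sum_A{:}x_A^px_A^q{:}$ and $\Omega=\sum_{p,q}\Omega^{pq}$, so that $\Omega^{pp}=2(\cox+1)L^p$. Write $S=P+\frac\hbar2B$, where $P(y)=\sum b^py^p$ and
\[
B=\sum_{p<q}B^{pq}\ ,\quad B^{pq}=E^{pq}+D^p-D^q\ ,\quad E^{pq}(y)=\sum_A[y,x_A]^px_A^q\ ,\quad D^p(y)=\partial y^p\ .
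\]
Note that $B^{qp}=-B^{pq}$. The algebra $\Vc_0^{\otimes r}$ has no $\g$-invariants of weight one. This shows that $*$ is symmetric on maps into it, and also that
\[
P*P=\sum_p\big(\dim\g\ (b^p)^2+\kappa\,\Omega^{pp}\big)\ ,\qquad P*B=4\dim\g\sum_p\rho_p\,\partial b^p\ ,\qquad B*P=0\ .
\]

For the remaining terms we use $(\partial y)_{(1)}=-y_{(0)}$ and the traces
\[
\Tr(\ad x\ad y)=2\cox\,(x,y)\ ,\qquad\Tr(\ad x\ad y\ad y')=\cox\,([x,y],y')\ .
\]
Multiplying the operator products in the separate factors gives $D^p*D^q=0$ and, for distinct $p,q,s$,
\begin{gather*}
E^{pq}*E^{pq}=-2\cox\,(\Omega^{pp}+\Omega^{qq})+2\cox^2\,\Omega^{pq}\ ,\\
E^{pq}*E^{ps}=-2\cox\,\Omega^{qs}\ ,\qquad D^p*E^{pq}=-2\cox\,\Omega^{pq}\ .
\end{gather*}
Hence
\begin{align*}
B^{pq}*B^{pq}&=-2\cox\,(\Omega^{pp}+\Omega^{qq})+2\cox(\cox-4)\,\Omega^{pq}\ ,\\
B^{pq}*B^{ps}&=-2\cox\,(\Omega^{pq}+\Omega^{ps}+\Omega^{qs})\ .
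\end{align*}
Each triple $p<q<s$ contributes the second expression to $B*B$ with total coefficient $2(1+1-1)=2$. Summing, we find
\[
B*B=\cox(\cox-2r)\,\Omega-\cox(\cox-2)\sum_p\Omega^{pp}\ .
\]
By \eqref{eq:numerology}, apart from the multiple of $\Omega$, each $\Omega^{pp}$ occurs in $S*S$ with coefficient $\kappa-\frac14\hbar^2\cox(\cox-2)=n\kappa$. Since $n\kappa\,\Omega^{pp}=2\kappa\,(\dim\g)\,L^p$, formula \eqref{eq:SS} follows. \qed

Substituting $S(y)=T(y)+\frac1r\,b\,y$ into \eqref{eq:SS}, we also get
\begin{equation}\label{eq:TT}
T*T=2\kappa\,(\dim\g)\,L^\circ+\mathrm{const}\cdot\Omega\ .
\end{equation}

\section{Virasoro primary fields}\label{app:virasoro}

We prove Proposition \ref{prop:virasoro}. Let $\Phi$ act from $M$ to $M'$, and regard it as a field on $M\oplus M'$ which vanishes on $M'$. By (P1) and (P2) it is local with respect to the generators of $\Wc_r^\circ$, and it is trivially local with itself. These fields therefore generate a vertex algebra \cite{Li}, which is a $\Wc_r^\circ$-module containing $\Phi$ as a vector. In this module $y_m\Phi=T(y)_m\Phi=0$ for $m\geq0$, and
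\[
\big(T(f)_{-1}^2+(2\nu-\hbar)\,f_{-1}T(f)_{-1}+\nu(\nu-\hbar)\,f_{-1}^2\big)\,\Phi=0\ .
\]
Apply $e_1^2$ and use \eqref{eq:xT}. The three terms give $-2\,T(e)_1T(f)_{-1}\Phi$, zero, and $2r(r-1)\,\nu(\nu-\hbar)\,\Phi$. Averaging over the adjoint group, we obtain
\begin{equation}\label{eq:T1T-1}
\sum_AT(x_A)_1\,T(x_A)_{-1}\,\Phi=r(r-1)\,\nu(\nu-\hbar)\,(\dim\g)\,\Phi\ .
\end{equation}

By skew-symmetry $\sum_AT(x_A)_{(2)}T(x_A)=0$. So the commutator formula gives
\[
(T*T)_m=\sum_A\Big(\big[T(x_A)_1,T(x_A)_{m-1}\big]-\big[T(x_A)_0,T(x_A)_m\big]\Big)\ .
\]
The modes $\Omega_m$ with $m\ge0$ kill $\Phi$. Hence \eqref{eq:TT} and \eqref{eq:T1T-1} give $L^\circ_m\Phi=0$ for $m>0$, and $L^\circ_0\Phi=\Delta_\nu\Phi$. In terms of operators this means that
\[
[L_m^\circ,\Phi(z)]=z^m\big([L_0^\circ,\Phi(z)]+m\,\Delta_\nu\,\Phi(z)\big)\ .
\]
By homogeneity, $[L_0^\circ,\Phi(z)]=(z\partial_z+c)\,\Phi(z)$ for a constant $c$. The field $z^{c-\Delta_\nu}\Phi(z)$ then satisfies the stated relations. \qed

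\end{document}
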